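\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\End}{\operatorname{End}}
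\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\proet}{\text{\rm pro\'et}}
\title[Torsion in the second Griffiths group]{Finiteness of Torsion in the Second Griffiths Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The Griffiths groups of a smooth complex projective variety can have infinite torsion from codimension three on. In codimension two the $n$-torsion is finite for each $n$, which leaves open whether the whole torsion subgroup is finite. We prove that it is finite for every complex abelian threefold, every abelian variety of CM type, every product of elliptic curves, and every Fermat threefold. For abelian varieties of CM type we determine the whole coniveau filtration with $\Q/\Z$-coefficients up to finite groups.

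For an arbitrary variety we obtain a conditional result: the Hodge and Tate conjectures imply that each primary component of the torsion is finite. For abelian varieties and products of curves they imply that the whole torsion subgroup is finite. The proofs rest on an integral estimate for the Hodge--Tate filtration, applied at every prime and through varying isomorphisms $\C\cong\C_p$.
\end{abstract}
\maketitle

\section{Introduction}
The Griffiths group of a smooth complex projective variety $X$ is
\[
 \Griff^c(X)=\CH^c(X)_{\mathrm{hom}}/\CH^c(X)_{\alg}.
\]
Its torsion subgroup can be nonzero \cite{Schoen92,Totaro97}, and Schoen asked whether it is always finite. Schreieder \cite{Schreieder} gave a negative answer for $c\geq3$; see also \cite{Alexandrou}. Since $\Griff^1(X)=0$, the remaining codimension is $c=2$.

There the Merkurjev--Suslin theorem \cite{MS} embeds the torsion subgroup into $(\Q/\Z)^r$ for some $r$. It can thus be infinite in only two ways: it may contain $\Q_p/\Z_p$ for some prime $p$, or it may have elements of order $p$ for infinitely many $p$. Over $\overline\F_q$ divisible torsion does occur, already on the cube of an elliptic curve \cite{Schoen95}. Over $\C$ we exclude both possibilities for large classes of varieties.

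\subsection*{Earlier work}
The problem amounts to bounding the classes in $H^3(X,\Z/p^n)$ that vanish on a dense Zariski open set. The idea of doing so with differential forms and $p$-adic Hodge theory is due to Bloch and Esnault \cite{BE}, who treated primes of good ordinary reduction. Schoen \cite{Schoen02} combined their method with complex multiplication for the cube of the Fermat cubic and primes $p\equiv1\pmod 3$. Totaro \cite{Totaro16} combined it with monodromy for a very general principally polarized abelian threefold. In that case each primary component of the torsion has finite exponent; see \cite[Appendix~A]{CTS}.

Farb, Kisin and Wolfson \cite{FKW} used prismatic cohomology to remove ordinarity at large primes of good reduction, and Scavia \cite{Scavia} applied their theorem to Schoen's example. The restriction of $p$-adic cohomology to the generic point has also been studied by Esnault, Kisin and Petrov, and by Caro and D'Addezio. Our estimates belong to this line of work, and we claim no priority for the underlying principle. To obtain finiteness one has to treat all primes, including the small primes and those of bad reduction, and one has to control every constituent of the cohomology.

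\subsection*{Notation and conventions}
Unless stated otherwise, varieties are smooth, connected and projective over $\C$, and cohomology is singular cohomology. For an abelian group $\Lambda$, the subgroup $N^cH^i(X,\Lambda)$ consists of the classes that vanish outside a Zariski closed subset of codimension at least $c$. We write $P^cH^i(X,\Q)$ for the largest rational Hodge substructure all of whose types $(a,b)$ satisfy $a,b\geq c$. It contains $N^cH^i(X,\Q)$, and the generalized Hodge conjecture predicts equality \cite{Grothendieck}. We say that $X$ is \emph{covered} by an abelian variety $A$ if it receives a dominant rational map either from $A$, or from a product of curves whose Jacobians have product $A$.

\begin{theorem}[Finite torsion]\label{thm:main}
The group $\Griff^2(X)_{\tors}$ is finite if $X$ is covered by an abelian variety $A$ of one of the following kinds:
\begin{enumerate}
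\item[(a)] $A$ has dimension three;
\item[(b)] $A$ is of CM type;
\item[(c)] $A$ is isogenous to a product of elliptic curves;
\item[(d)] $A$ has odd dimension and $\End(A)=\Z$.
\end{enumerate}
For the Fermat threefold of degree $m$ it is finite, and every prime factor of its order divides $6m$.
\end{theorem}

No genericity is assumed. Part (a) uses Markman's proof of the Hodge conjecture for abelian fourfolds \cite{Markman}. Part (b), the assertion on Fermat threefolds, and the next two statements use the generalized Hodge conjecture for abelian varieties of CM type, proved in \cite{OpenAI}.

\begin{theorem}[Coniveau with torsion coefficients]\label{thm:coniveau}
Let $A$ be a complex abelian variety of CM type. For all $i$ and $c$, the map
\[
 N^cH^i(A,\Q)\longrightarrow N^cH^i(A,\Q/\Z)
\]
has finite cokernel.
\end{theorem}

Let $J^{2c-1}(A)$ be the intermediate Jacobian, and let $J^{2c-1}_{\alg}(A)$ be the image in it of the algebraically trivial cycles.

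\begin{corollary}[Higher codimension]\label{cor:AJ}
For $A$ of CM type and every $c$, the Abel--Jacobi image of $\Griff^c(A)_{\tors}$ in $J^{2c-1}(A)/J^{2c-1}_{\alg}(A)$ is finite.
\end{corollary}

For arbitrary varieties we do not have an unconditional answer. In the next statement, the Tate conjecture is taken over finitely generated fields of characteristic zero and includes semisimplicity of the Galois representations.

\begin{theorem}[Arbitrary varieties]\label{thm:conditional}
Assume the Hodge and Tate conjectures. Then $\Griff^2(X)[p^\infty]$ is finite for every $X$ and every prime $p$. If $X$ is covered by any abelian variety, then $\Griff^2(X)_{\tors}$ is finite.
\end{theorem}

The argument has two steps. First, a class of coniveau $c$ modulo $p^n$ is $p$-adically close to the $c$-th step of the Hodge--Tate filtration. Second, coniveau does not depend on an isomorphism $\C\cong\C_p$, whereas the Hodge--Tate filtration does. Given a constituent of the $p$-adic cohomology, we choose the isomorphism so that this constituent stays away from the filtration step.

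Section~\ref{sec:generic} translates the problem to the generic point, and Section~\ref{sec:estimate} proves the $p$-adic estimates. Section~\ref{sec:CM} treats complex multiplication. Section~\ref{sec:galois} brings in the Galois action and completes the proofs. Section~\ref{sec:scope} records what remains open. The appendix verifies the rational statements needed in degree three.

\section{Torsion and the generic point}\label{sec:generic}
\subsection{The divisibility defect}
Put $H^i(\C(X),\Lambda)=\varinjlim_UH^i(U,\Lambda)$, where $U$ runs through the dense Zariski open subsets. By the norm residue theorem, $H^i(\C(X),\Z)$ is torsion-free \cite[Th\'eor\`eme~3.1]{CTV}.

\begin{definition}
Let $T^i(X)$ be the image of $H^i(X,\Z)$ in $H^i(\C(X),\Z)$, and let
\[
 D^i(X)=\bigl(H^i(\C(X),\Z)/T^i(X)\bigr)_{\tors}.
\]
\end{definition}

Thus $T^i(X)$ is a lattice in the Hodge structure $H^i(X,\Q)/N^1$, and $D^i(X)$ is a subgroup of $T^i(X)\otimes\Q/\Z$. For $\alpha\in H^i(X,\Z)$, the Bockstein sequence gives
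\begin{equation}\label{eq:membership}
 \alpha/n\in D^i(X)\quad\Longleftrightarrow\quad
 \alpha\bmod n\in N^1H^i(X,\Z/n).
\end{equation}

\begin{proposition}[Bloch--Ogus description]\label{prop:BO}
One has $\Griff^2(X)_{\tors}\cong D^3(X)$.
\end{proposition}
\begin{proof}
Let $H^3_{\mathrm{nr}}$ be the kernel of the residue map $H^3(\C(X),\Z)\to\bigoplus_ZH^2(\C(Z),\Z)$, the sum being over prime divisors. By \cite{BO}, $\Griff^2(X)\cong H^3_{\mathrm{nr}}/T^3(X)$. The target of the residue map is torsion-free. Hence $H^3_{\mathrm{nr}}/T^3(X)$ and $H^3(\C(X),\Z)/T^3(X)$ have the same torsion subgroup.
\end{proof}

\subsection{Correspondences}
By a correspondence we mean a cycle $\Gamma$ of dimension $\dim X$ on $X\times Y$. It induces $\Gamma^*:H^i(Y,\Lambda)\to H^i(X,\Lambda)$.

\begin{lemma}\label{lem:correspondence}
The map $\Gamma^*$ preserves $N^1$. It therefore induces compatible maps $T^i(Y)\to T^i(X)$ and $D^i(Y)\to D^i(X)$.
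\end{lemma}
\begin{proof}
We may assume $\Gamma$ is prime. Let $W$ be a resolution, with projections $r:W\to X$ and $q:W\to Y$, so that $\Gamma^*=r_*q^*$. A class in $N^1$ vanishes in a Zariski neighbourhood of every point \cite{BO}, so $q^*$ preserves $N^1$. So does $r_*$, because $\dim W=\dim X$. Now use \eqref{eq:membership}.
\end{proof}

\begin{lemma}[Reduction to abelian varieties]\label{lem:covered}
Suppose $X$ is covered by $A$. If $D^i(A)$ is finite, so is $D^i(X)$. If $N^1=P^1$ on $H^i(A,\Q)$, the same holds on $H^i(X,\Q)$.
\end{lemma}
\begin{proof}
We first find a correspondence inducing an injection $T^i(X)\to T^i(A)$. The lattice $T^i$ is a birational invariant. Let $g:Y\to X$ be a surjective morphism, and let $Z\subset Y$ be a general linear section of dimension $\dim X$. If $g^*\alpha\in N^1$, restriction to $Z$ and pushforward to $X$ give $\deg(Z/X)\alpha\in N^1$. So a dominant rational map $Y\dashrightarrow X$ induces an injection $T^i(X)\to T^i(Y)$. If $Y$ is a product of curves, its rational motive is a direct summand of that of the product $A$ of their Jacobians. This gives an injection $T^i(Y)\to T^i(A)$.

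An injection of lattices has finite kernel after tensoring with $\Q/\Z$, which proves the first assertion. By semisimplicity of polarizable Hodge structures, $N^1=P^1$ holds exactly when every nonzero Hodge substructure of $T^i\otimes\Q$ has a nonzero $(i,0)$-part. This property passes to substructures.
\end{proof}

\section{Coniveau and the Hodge--Tate filtration}\label{sec:estimate}
\subsection{The comparison theorems}
Fix a prime $p$. Let $\cO\subset\C_p$ be the valuation ring and $\fm$ its maximal ideal. Put $f=\zeta_p-1$, so that $|f|=|p|^{1/(p-1)}$. We trivialize all twists. For a field isomorphism $\iota:\C\to\C_p$, put $X_\iota=X\otimes_{\C,\iota}\C_p$. We identify $H^i(X,\Z/p^n)$ with the \'etale cohomology of $X_\iota$; this respects coniveau. Write
\[
 H=H^i(X,\Z_p)\otimes_{\Z_p}\C_p,\qquad
 L=\im\bigl(H^i(X,\Z_p)\otimes_{\Z_p}\cO\to H\bigr).
\]
We use the following two results.

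\begin{theorem}[Scholze]\label{thm:scholze}
For a smooth proper rigid variety $Y$ over $\C_p$, the map
\[
 H^i(Y,\Z_p)\otimes\cO\longrightarrow H^i(Y_{\proet},\widehat\cO^+)
\]
has kernel and cokernel killed by $\fm$. There is a functorial Hodge--Tate spectral sequence
\[
 E_2^{a,b}=H^a(Y,\Omega^b)\Longrightarrow H^{a+b}(Y,\Z_p)\otimes\C_p.
\]
\end{theorem}
See \cite[Theorem~5.1]{Scholze} and \cite[Theorem~3.20]{ScholzeSurvey}. For $Y=X_\iota$ the spectral sequence degenerates for dimension reasons. It defines a decreasing filtration $F^\bullet_\iota$ on $H$, with
\begin{equation}\label{eq:graded}
 F^a_\iota/F^{a+1}_\iota\cong H^a(X,\Omega^{i-a})\otimes_{\C,\iota}\C_p
\end{equation}
compatibly with pullbacks.

\begin{theorem}[Bhatt--Morrow--Scholze]\label{thm:BMS}
Let $\fY$ be a smooth $p$-adic formal scheme over $\cO$ with generic fibre $Y$, and let $\nu:Y_{\proet}\to\fY_{\mathrm{Zar}}$ be the natural map. Put $K=R\nu_*\widehat\cO^+$ and $\tOm=L\eta_fK$. Then
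\[
 \mathcal H^b(\tOm)\cong\mathcal H^b(K)/\mathcal H^b(K)[f]\cong\Omega^b_{\fY}.
\]
There are maps $u:\tau^{\leq i}K\to\tau^{\leq i}\tOm$ and $v:\tau^{\leq i}\tOm\to\tau^{\leq i}K$ whose two composites are multiplication by $f^i$.
\end{theorem}
See \cite[Theorem~8.3, Lemmas~6.4 and~6.9]{BMS}. After inverting $p$, the displayed isomorphism agrees, up to a nonzero constant, with the one defining the Hodge--Tate spectral sequence \cite[Section~8.2]{BMS}. In particular, if $\fY$ is a model of $X_\iota$, then $F^c_\iota$ is the image of $H^i(\fY,\tau^{\leq i-c}K)[1/p]$.

\subsection{An estimate in arbitrary coniveau}
A \emph{good model} of $X_\iota$ is a smooth projective $\cO$-scheme $\cX$ with generic fibre $X_\iota$ such that all the modules $H^a(\cX,\Omega^b)$ are free.

\begin{proposition}[Integral estimate]\label{prop:estimate}
Suppose $X_\iota$ has a good model. Let $\alpha\in H^i(X,\Z_p)$, and suppose the image of $\alpha/p^n$ in $H^i(X,\Q_p/\Z_p)$ lies in $N^c$. Then, inside $H$,
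\begin{equation}\label{eq:estimate}
 \fm f^i\alpha\subset p^nL+F^c_\iota.
\end{equation}
\end{proposition}
\begin{proof}
The conclusion is unchanged when $(\alpha,n)$ is replaced by $(p^k\alpha,n+k)$. We may therefore assume that $\alpha\bmod p^n$ vanishes in $H^i(X_\iota\setminus Z,\Z/p^n)$, for a closed subset $Z$ of codimension at least $c$.

Let $\fX$ be the $p$-adic completion of the good model $\cX$. The closure of $Z$ in $\cX$ is flat and projective over $\cO$, so its special fibre $Z_0$ has codimension at least $c$ in that of $\cX$. Put $\fU=\fX\setminus Z_0$. The generic fibre of $\fU$ does not meet $Z$. Hence the restriction of $\alpha$ to it is divisible by $p^n$ in pro-\'etale cohomology with $\widehat\Z_p$-coefficients. Let $\alpha_K$ be the image of $\alpha$ in $H^i(\fX,K)=H^i(\fX,\tau^{\leq i}K)$, and put
\[
 \beta=u(\alpha_K)\in H^i(\fX,\tau^{\leq i}\tOm)=H^i(\fX,\tOm).
\]
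Then $\beta|_{\fU}$ is divisible by $p^n$.

Consider $Q=\tau^{\geq i-c+1}\tOm$. The cohomology sheaves of the cone $Q/p^n$ are the sheaves $\Omega^b/p^n$ with $b\geq i-c+1$. We have
\[
 H^a_{Z_0}(\fX,\Omega^b/p^n)=0\qquad(a<c).
\]
Indeed, $\cX\otimes\cO/p^n$ and $Z_0$ descend to an Artinian ring $\cO_F/p^n$ with $F/\Q_p$ finite. The descended scheme is Cohen--Macaulay, and local cohomology commutes with the flat extension to $\cO/p^n$. It follows that $H^j_{Z_0}(\fX,Q/p^n)=0$ for $j\leq i$. Thus
\[
 H^i(\fX,Q/p^n)\longrightarrow H^i(\fU,Q/p^n)
\]
is injective, and the image of $\beta$ in $H^i(\fX,Q)$ is divisible by $p^n$.

The spectral sequence $H^a(\fX,\Omega^b)\Rightarrow H^{a+b}(\fX,\tOm)$ degenerates after inverting $p$. Its terms are torsion-free, so it degenerates integrally. Hence $H^i(\fX,\tOm)\to H^i(\fX,Q)$ is surjective, and
\[
 \beta\in p^nH^i(\fX,\tOm)+\im H^i(\fX,\tau^{\leq i-c}\tOm).
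\]
Applying $v$ gives
\[
 f^i\alpha_K\in p^nH^i(\fX,K)+\im H^i(\fX,\tau^{\leq i-c}K).
\]
The second summand maps into $F^c_\iota$. By Theorem~\ref{thm:scholze}, $\fm H^i(\fX,K)$ maps into $L$. This proves \eqref{eq:estimate}.
\end{proof}

The loss in \eqref{eq:estimate} is smaller than one power of $p$ once $p>i+1$. Explicitly, for a nonzero finite free $\cO$-module $M$,
\begin{equation}\label{eq:threshold}
 \fm f^iM\subset pM\quad\Longrightarrow\quad p\leq i+1.
\end{equation}

\subsection{Coniveau one without a model}
Let $\theta_\iota:H\to H^0(X_\iota,\Omega^i)$ be the surjection with kernel $F^1_\iota$.

\begin{proposition}[Arbitrary reduction]\label{prop:bad}
Let $X$, $p$ and $\iota$ be arbitrary. If $\alpha\in H^i(X,\Z_p)$ and $\alpha\bmod p^n\in N^1H^i(X,\Z/p^n)$ for every $n$, then $\theta_\iota(\alpha)=0$.
\end{proposition}
\begin{proof}
Inside an affine open subset $U\subset X_\iota$, choose an analytic open subset isomorphic to a closed unit polydisc. It is the generic fibre of $\fY=\operatorname{Spf}\cO\langle t_1,\dots,t_d\rangle$. By Theorem~\ref{thm:BMS}, the class $\alpha$ defines a form $\omega\in H^0(\fY,\Omega^i)$. Up to a nonzero constant, $\omega$ is the restriction of $\theta_\iota(\alpha)$.

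Fix $n$, and choose a nonzero regular function $g$ on $U$ such that $\alpha\bmod p^n$ vanishes where $g\neq0$. Scale $g$ to have Gauss norm one on the polydisc, and let $\fU\subset\fY$ be the open subset where it is invertible. On the generic fibre of $\fU$, the class $\alpha$ is divisible by $p^n$. So $\omega|_{\fU}$ is divisible by $p^n$. By Gauss's lemma, $g$ is not a zero divisor in $\cO\langle t\rangle/p^n$. Hence $\omega$ is divisible by $p^n$. As $n$ is arbitrary, $\omega=0$, and an algebraic form that vanishes on a polydisc is zero.
\end{proof}

\begin{lemma}[Equivariance]\label{lem:equivariance}
The map $\theta_\iota$ factors through $T^i(X)\otimes\C_p$ and commutes with correspondences.
\end{lemma}
\begin{proof}
The first assertion follows from Proposition~\ref{prop:bad}. For the second, write $\Gamma^*=r_*q^*$ as in Lemma~\ref{lem:correspondence}. Only $r_*$ needs attention. If $r$ is not surjective, it acts as zero both on $T^i$ and on holomorphic forms. Otherwise choose a generically finite morphism $\pi:Z\to X$ such that $\C(Z)$ is a Galois closure of $\C(W)/\C(X)$, and such that the embeddings of $\C(W)$ over $\C(X)$ define morphisms $s_1,\dots,s_e:Z\to W$. The identity $\pi^*r_*=\sum_js_j^*$ holds for forms. It also holds for cohomology classes on a dense open set, hence on $T^i$. Since $\theta_\iota$ commutes with pullbacks and $\pi^*$ is injective on forms, the claim follows.
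\end{proof}

\section{Complex multiplication}\label{sec:CM}
\subsection{A multiplicity-one criterion}
\begin{proposition}\label{prop:multiplicity-one}
Let $X$ have torsion-free integral cohomology. Let $R\subset\End H^i(X,\Z)$ be a subring generated by pullbacks along finite surjective self-maps of $X$. Suppose $E=R\otimes\Q$ is a product of number fields and $H^i(X,\Q)$ is free of rank one over $E$. Let $p$ be a prime such that $X_\iota$ has a good model for every $\iota:\C\cong\C_p$. Then the image of $N^cH^i(X,\Q_p/\Z_p)$ in
\[
 H^i(X,\Q_p/\Z_p)/\im\bigl(P^cH^i(X,\Q)\otimes\Q_p\bigr)
\]
is finite. It is zero if $p>i+1$ and $R\otimes\Z_p$ is \'etale over $\Z_p$.
\end{proposition}
\begin{proof}
Put $N=N^cH^i(X,\Q_p/\Z_p)$. It is an $R$-submodule, because finite surjective maps preserve codimension. Write $E=\prod E_j$ and $H^i(X,\Q)=\bigoplus U_j$. For a place $\lambda\mid p$ of $E_j$, put $U_\lambda=U_j\otimes_{E_j}E_{j,\lambda}$. Call $\lambda$ \emph{excluded} if $U_j\not\subset P^c$.

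Fix an excluded $\lambda$. Each embedding $\tau:E_j\to\C$ occurs exactly once in $H^i(X,\C)$, so its eigenline has a single Hodge type. By Hodge symmetry, some $\tau$ has its eigenline in $H^a(X,\Omega^{i-a})$ with $a<c$. Choose $\iota$ so that $\iota\tau$ induces $\lambda$. Let $\pi\in E\otimes\C_p$ be the idempotent belonging to $\iota\tau$. By \eqref{eq:graded}, the character $\iota\tau$ does not occur in $F^c_\iota$. Thus
\begin{equation}\label{eq:projector}
 \pi(F^c_\iota)=0,\qquad \pi(U_\lambda)\neq0,\qquad
 \pi(U_{\lambda'})=0\quad(\lambda'\neq\lambda).
\end{equation}

Let $M$ be the set of $\alpha\in H^i(X,\Z_p)$ with $\alpha/p^n\in N$ for all $n$. As a subgroup of $(\Q_p/\Z_p)^r$, the group $N$ is the sum of $M\otimes\Q_p/\Z_p$ and a finite group. The space $M[1/p]$ is a sum of some of the $U_{\lambda'}$. Proposition~\ref{prop:estimate} and \eqref{eq:projector} give $\fm f^i\pi(M)\subset p^n\pi(L)$ for all $n$. So $\pi(M)=0$, and no excluded place occurs in $M[1/p]$. This proves finiteness.

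Now suppose $R\otimes\Z_p$ is \'etale. Then $H^i(X,\Z_p)=\bigoplus H_\lambda$, where $H_\lambda$ is free of rank one over an unramified extension of $\Z_p$. Correspondingly $N=\bigoplus N_\lambda$. Suppose $N_\lambda\neq0$ for an excluded $\lambda$. Then $N_\lambda$ contains the simple module $p^{-1}H_\lambda/H_\lambda$, so Proposition~\ref{prop:estimate} applies with $n=1$ to every $\alpha\in H_\lambda$. The free $\cO$-module $\pi(L)$ is nonzero and is generated by $\pi(H_\lambda)$. We obtain $\fm f^i\pi(L)\subset p\pi(L)$, and \eqref{eq:threshold} gives $p\leq i+1$.
\end{proof}

\subsection{Abelian varieties and Fermat threefolds}
\begin{proof}[Proof of Theorem~\ref{thm:coniveau}]
Choose a commutative semisimple subalgebra $F\subset\End(A)\otimes\Q$ of dimension $2\dim A$. Let $R$ be generated by the pullbacks along the isogenies in $F$. The space $H^i(A,\C)=\bigwedge^iH^1(A,\C)$ is a sum of lines indexed by the $i$-element sets $\Sigma$ of homomorphisms $F\to\C$. An isogeny $\varphi$ acts on the line indexed by $\Sigma$ as $\prod_{\sigma\in\Sigma}\sigma(\varphi)$. These characters are distinct, since the isogenies are Zariski dense in $F$. Hence $R\otimes\Q$ is a product of number fields, over which $H^i(A,\Q)$ is free of rank one.

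An abelian variety of CM type is defined over a number field and has potentially good reduction everywhere \cite{SerreTate}. The Hodge cohomology of an abelian scheme over $\cO$ is free. So Proposition~\ref{prop:multiplicity-one} applies at every prime, and its last assertion applies at all but finitely many. Therefore
\begin{equation}\label{eq:hodge-version}
 \text{the image of }N^cH^i(A,\Q/\Z)\text{ in }
 H^i(A,\Q/\Z)/\im P^cH^i(A,\Q)\text{ is finite.}
\end{equation}
By \cite{OpenAI}, $P^cH^i(A,\Q)=N^cH^i(A,\Q)$ for every abelian variety of CM type. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and of the Fermat case]
If $X$ has torsion-free cohomology, then
\begin{equation}\label{eq:D-cokernel}
 D^3(X)=N^1H^3(X,\Q/\Z)/\im N^1H^3(X,\Q).
\end{equation}
Part (b) thus follows from Theorem~\ref{thm:coniveau}, Lemma~\ref{lem:covered} and Proposition~\ref{prop:BO}.

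The Fermat threefold $X$ of degree $m$ is dominated by the cube of the Fermat curve \cite{SK}, whose Jacobian is of CM type. So $D^3(X)$ is finite, and Lemma~\ref{lem:covered} gives $N^1=P^1$ on $H^3(X,\Q)$. The diagonal group $\mu_m^5$ acts on $H^3(X,\C)$ with multiplicities at most one \cite{SK}. Let $R$ be the image of its integral group ring. For $p\nmid m$, the ring $R\otimes\Z_p$ is \'etale, and the Fermat equation defines a good model \cite{Deligne}. By Proposition~\ref{prop:multiplicity-one} and \eqref{eq:D-cokernel}, $D^3(X)$ has no $p$-torsion if $p\nmid m$ and $p\geq5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AJ}]
The group $\CH^c(A)_{\alg}$ is divisible, so a torsion element of $\Griff^c(A)$ is represented by a torsion element $z$ of $\CH^c(A)_{\mathrm{hom}}$. Write $nz=\sum_j\operatorname{div}(g_j)$, where the $g_j$ are nonconstant rational functions on subvarieties $W_j$ of codimension $c-1$. Choose an integral chain $\gamma$ with boundary $z$. The chain $\gamma'=\sum_jg_j^{-1}[0,\infty]$, suitably oriented, has boundary $nz$ and contributes zero to the Abel--Jacobi integrals. Hence the Abel--Jacobi invariant of $z$ is the class of $\gamma-\gamma'/n$ in $J^{2c-1}(A)_{\tors}=H^{2c-1}(A,\Q/\Z)$. Modulo integral chains it is supported on $\bigcup W_j$, so it lies in $N^{c-1}$; compare \cite{Bloch}. The torsion subgroup of $J^{2c-1}_{\alg}(A)$ is the image of $N^{c-1}H^{2c-1}(A,\Q)$. Now apply Theorem~\ref{thm:coniveau}.
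\end{proof}

\section{The Galois action}\label{sec:galois}
\subsection{A general criterion}
Fix $X$ and $i$, and abbreviate $T=T^i(X)$, $D=D^i(X)$ and $T_p=T\otimes\Z_p$. Choose a model of $X$ over a finitely generated field $k\subset\C$. The group $\operatorname{Aut}(\C/k)$ acts on \'etale cohomology through its quotient $\Gal(\bar k/k)$, and it permutes the dense open subsets of $X$. So the Galois group acts on $T_p$, and by \eqref{eq:membership} it preserves $D[p^\infty]\subset T\otimes\Q_p/\Z_p$.

In this section $R\subset\End(T)$ is the ring of all operators induced by correspondences. Let $B_p\subset\End(T_p)$ be the $\Z_p$-algebra generated by $R$ and the Galois group. Then $D[p^\infty]$ is a $B_p$-module.

\begin{proposition}\label{prop:galois}
Suppose $N^1=P^1$ on $H^i(X,\Q)$. Let $E\subset R\otimes\Q$ be a unital subalgebra that is a product of number fields.
\begin{enumerate}
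\item If $B_p[1/p]$ contains all $E$-linear endomorphisms of $T_p[1/p]$, then $D[p^\infty]$ is finite.
\item If $B_p$ contains all $E$-linear endomorphisms of $T_p$ for almost all $p$, then $D[p]=0$ for almost all $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $E=\prod E_j$ and $T\otimes\Q=\bigoplus U_j$, and define $U_\lambda$ as before. Since $N^1=P^1$, each $U_j$ has a nonzero $(i,0)$-part. Choose an embedding $\tau_j:E_j\to\C$ that occurs in $H^0(X,\Omega^i)$. Suppose $\iota\tau_j$ induces $\lambda$, and let $\pi\in E\otimes\C_p$ be its idempotent. The map $\theta_\iota$ is surjective, and it is $E$-linear by Lemma~\ref{lem:equivariance}. Hence
\begin{equation}\label{eq:theta-projector}
 \pi\theta_\iota(U_\lambda)\neq0,\qquad
 \pi\theta_\iota(U_{\lambda'})=0\quad(\lambda'\neq\lambda).
\end{equation}

For (1), let $M$ be the set of $t\in T_p$ with $t/p^n\in D$ for all $n$. By hypothesis, $M[1/p]$ is a sum of some of the $U_\lambda$. By Proposition~\ref{prop:bad} it is killed by every $\theta_\iota$. So \eqref{eq:theta-projector} gives $M=0$, and $D[p^\infty]$ is finite.

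For (2), we first show that for almost all $\lambda$ the isomorphism $\iota$ can be chosen so that $X_\iota$ has a good model. Spread $X$ out to a smooth projective scheme over a finitely generated subring $S\subset\C$, with free Hodge cohomology. We may assume that $S$ contains the ring of integers of $E_j$, embedded by $\tau_j$. By Noether normalization, there is an integer $N\geq1$ such that $S[1/N]$ is finite over a polynomial ring $\cO_{E_j}[1/N][x_1,\dots,x_r]$. For $p\nmid N$, embed $E_j$ in $\C_p$ according to $\lambda$, and send the $x_s$ to algebraically independent elements of $\Z_p$. This extends to an embedding of the fraction field of $S$, which maps $S$ into $\cO$ by integrality. Any extension to an isomorphism $\iota:\C\cong\C_p$ has the required properties.

For almost all $p$, the ring $\cO_E\otimes\Z_p$ is \'etale and contained in $R\otimes\Z_p$. Then $T_p=\bigoplus T_\lambda$. If $D[p]\neq0$, the hypothesis on $B_p$ shows that $D[p]$ contains $p^{-1}T_\lambda/T_\lambda$ for some $\lambda$. Choose $\iota$ as above, and apply Proposition~\ref{prop:estimate} with $c=n=1$ to lifts of the elements of $T_\lambda$. By \eqref{eq:theta-projector}, the finite free module $\pi\theta_\iota(L)$ is nonzero and generated by $\pi\theta_\iota(T_\lambda)$. We obtain
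\[
 \fm f^i\,\pi\theta_\iota(L)\subset p\,\pi\theta_\iota(L),
\]
and \eqref{eq:threshold} gives $p\leq i+1$.
\end{proof}

\subsection{Abelian varieties}
Let $G$ be the Mumford--Tate group of an abelian variety $A$. The Mumford--Tate conjecture states that, after enlarging $k$, the Galois image $\Gamma_p$ is an open subgroup of $G(\Z_p)$. Cadoret and Moonen prove that, if it holds for $A$, the index $[G(\Z_p):\Gamma_p]$ is bounded independently of $p$ \cite[Theorem~A]{CM}.

\begin{proposition}\label{prop:abelian}
Let $A$ be a complex abelian variety such that
\begin{enumerate}
\item[(i)] $N^1=P^1$ on $H^3(A,\Q)$;
\item[(ii)] every Hodge endomorphism of $H^3(A,\Q)$ is algebraic;
\item[(iii)] $A$ satisfies the Mumford--Tate conjecture.
\end{enumerate}
Then $D^3(A)$ is finite.
\end{proposition}
\begin{proof}
Let $C\subset\End(T\otimes\Q)$ be the span of $G(\Q)$, and put $C_\Z=C\cap\End(T)$. Since $G$ is connected and reductive, $C$ is semisimple. By (ii) its commutant is $R\otimes\Q$. Let $E$ be their common centre. A semisimple algebra and its commutant together generate all endomorphisms that are linear over the centre. Hence $C_\Z$ and $R$ generate a subring of finite index in the ring of $E$-linear endomorphisms of $T$.

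The open subgroup $\Gamma_p$ is Zariski dense, so it spans $C\otimes\Q_p$. Thus Proposition~\ref{prop:galois}(1) applies for every $p$. For part (2), it suffices to show that $\Gamma_p$ spans $C_\Z\otimes\Z_p$ for almost all $p$.

Choose a basis $g_1,\dots,g_s\in G(\Q)$ of $C$. For almost all $p$, the group $G$ has a connected reductive model over $\Z_p$ that maps to $C_\Z\otimes\Z_p$, and the $g_j$ are integral points forming a basis of this module. Suppose $\Gamma_p$ does not span. Then some nonzero linear form on $C_\Z/p$ vanishes on the image of $\Gamma_p$. It is nonzero at some $g_j$, so it cuts out a proper closed subset of $G_{\F_p}$ of bounded degree. That subset has $O(p^{\dim G-1})$ rational points. But the image of $\Gamma_p$ has bounded index in $G(\F_p)$, and $|G(\F_p)|\geq(p-1)^{\dim G}$. This is impossible for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a), (c), (d)]
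By Lemma~\ref{lem:covered} and Proposition~\ref{prop:BO}, it suffices to check the hypotheses of Proposition~\ref{prop:abelian}.

Condition (iii) holds for elliptic curves by Serre, for simple abelian varieties of prime dimension \cite{Chi}, and for products of abelian varieties that satisfy it \cite{Commelin}. In case (d) it is a theorem of Serre, and $G$ is the full group of symplectic similitudes; see \cite{Pink}. The results stated over number fields extend to finitely generated fields by specialization \cite{Noot}.

In all three cases the Hodge classes on the powers of $A$ are generated by divisor classes. This is proved in \cite{MZ} for (a) and in \cite{Imai} for (c), and for (d) it is symplectic invariant theory. So (ii) holds. Condition (i) is verified in Appendix~\ref{app:degree-three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conditional}]
The Hodge structure $P^1H^3(X,\Q)(1)$ is polarizable of type $(1,0)+(0,1)$, so it is a quotient of $H^1$ of a curve. By the Hodge conjecture, the quotient map is induced by a family of codimension-two cycles. Hence $N^1=P^1$ in degree three; compare \cite{Grothendieck}.

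Enlarge $k$ so that generators of $R$ are defined over it. By semisimplicity, $T_p[1/p]$ is a direct summand of the Galois representation $H^3(X,\Q_p)$. The Tate conjecture for $X\times X$ then shows that $R\otimes\Q_p$ is the commutant of the Galois group on $T_p[1/p]$. So $R\otimes\Q$ is semisimple; let $E$ be its centre. By the double centralizer theorem, $B_p[1/p]$ is the algebra of all $E$-linear endomorphisms. Propositions~\ref{prop:galois}(1) and~\ref{prop:BO} give the first assertion.

For an abelian variety, the two conjectures imply the Mumford--Tate conjecture, since the two reductive groups in question have the same tensor invariants. The second assertion follows from Proposition~\ref{prop:abelian} and Lemma~\ref{lem:covered}.
\end{proof}

\section{Scope, inputs, and open questions}\label{sec:scope}
Schoen's question in codimension two is answered here for the varieties of Theorem~\ref{thm:main}. It is not settled for all varieties. Two recent preprints are used, and both only with rational coefficients. The theorem of \cite{OpenAI} serves to replace $P^c$ by $N^c$; statement \eqref{eq:hodge-version} does not depend on it. The theorem of \cite{Markman} is used once, in the appendix.

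\begin{question}[Large primes]
Do the Hodge and Tate conjectures imply that $\Griff^2(X)[p]=0$ for almost all $p$, for every $X$?
\end{question}
By Proposition~\ref{prop:galois}(2), it would suffice to know that $R$ and the Galois group generate the expected order at almost all primes.

\begin{question}[Uniformity]
Is the order of $\Griff^2(A)_{\tors}$ bounded as $A$ ranges over all complex abelian threefolds?
\end{question}
The exceptional primes in our proof depend on $A$, through its reduction, its endomorphism ring and its Galois image.

\appendix
\section{The rational coniveau filtration in degree three}\label{app:degree-three}
We check that $N^1=P^1$ on $H^3(A,\Q)$ in cases (a), (c) and (d) of Theorem~\ref{thm:main}. The computations are standard. The assertion depends only on the isogeny class of $A$. Put $V=H^1(A,\Q)$, and note that $\NS(A)\wedge V\subset N^1$.

Call a Hodge structure of weight three \emph{essential} if it has a nonzero $(3,0)$-part and its irreducible constituents over $\overline\Q$, under the Hodge group, are all Galois conjugate. Such a structure is isotypic over $\Q$, so each of its nonzero substructures has a nonzero $(3,0)$-part. It therefore suffices to write $\bigwedge^3V$ as a sum of essential structures and subspaces of $N^1$.

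\subsection*{Symplectic Hodge group}
In case (d) we may assume $\dim A\geq3$. Then $\bigwedge^3V$ is the sum of $\NS(A)\wedge V$ and the primitive part. The latter is absolutely irreducible and contains the $(3,0)$-forms.

\subsection*{Products of elliptic curves}
The Hodge group has one factor for each isogeny class \cite{Imai}. The factor is $\mathrm{SL}_2$, or a one-dimensional torus in the CM case. Modulo $N^1$, only the K\"unneth components $H^1(E_1)\otimes H^1(E_2)\otimes H^1(E_3)$ remain. Remove from such a component the products of divisor classes with $H^1$. What is left is a tensor product over the isogeny classes that occur. A class occurring $r$ times contributes $\operatorname{Sym}^r$ of the standard representation, or a sum of two characters $\chi^r\oplus\bar\chi^r$. At most three imaginary quadratic fields are involved, and three distinct ones are always linearly disjoint. So the constituents are Galois conjugate, and what is left is essential.

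\subsection*{An elliptic curve times a simple surface}
Let $A=E_1\times S$, and let $T_S\subset H^2(S,\Q)$ be the transcendental part. Modulo $N^1$, only $H^1(E_1)\otimes T_S$ remains. The Hodge group is the product of those of $E_1$ and $S$ \cite{MZ}. The structure $T_S$ is irreducible. Its endomorphism field is totally real unless $S$ is of CM type, and then it is the reflex field, a primitive quartic CM field. In neither case does it contain an imaginary quadratic field. Its tensor product with $\End(E_1)\otimes\Q$ is therefore a field, and $H^1(E_1)\otimes T_S$ is essential.

\subsection*{Simple threefolds}
The field $F=\End(A)\otimes\Q$ is $\Q$, totally real cubic, imaginary quadratic with signature $(2,1)$, or a sextic CM field. In each case the Hodge group is the centralizer of $F$ in the symplectic group \cite{MZ}. The case $F=\Q$ was treated above. For cubic $F$, the quotient $\bigwedge^3V/(\NS(A)\wedge V)$ is the tensor product of the three standard representations of $\mathrm{SL}_2^3$, which is essential.

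For quadratic $F$, write $V\otimes\overline\Q=W\oplus W^\vee$. The same quotient is the sum of $\bigwedge^3_FV$ and two conjugate irreducible representations of dimension six, contained in $\bigwedge^2W\otimes W^\vee$ and its dual. The sum of these two is essential.

For sextic $F$, the quotient is a sum of eight lines indexed by the CM types of $F$. If $F$ has no imaginary quadratic subfield, they form one Galois orbit and the quotient is essential. If $F$ has such a subfield $F_0$, there are two orbits. The six primitive types, which include the type of $A$, span an essential structure. The two induced types span $\bigwedge^3_{F_0}V$.

It remains to treat $\bigwedge^3_{F_0}V$ for an imaginary quadratic field $F_0\subset F$. This Hodge structure has rank two and type $(2,1)+(1,2)$, so it is isomorphic to $H^1(E',\Q)(-1)$ for an elliptic curve $E'$. The isomorphism is a Hodge class of codimension two on the abelian fourfold $E'\times A$. It is algebraic by \cite{Markman}, and so its image lies in $N^1$.

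\end{document}
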